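\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}[1][Proof]{\par\noindent{\em #1.}\ }{\hfill$\Box$\par\medskip}

\DeclareMathOperator{\Cr}{Cr}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{The Hopf property for groups of birational transformations of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
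\maketitle

\begin{abstract}
We prove that every finitely generated group of birational transformations of a surface is Hopfian. The main step is that the plane Cremona group over a finite field is relatively hyperbolic.
\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

A group is \emph{Hopfian} if each of its surjective endomorphisms is injective. Malcev \cite{Malcev} proved that finitely generated linear groups are residually finite, and that finitely generated residually finite groups are Hopfian. Bass and Lubotzky \cite{BL} extended the first statement to groups of automorphisms of varieties, by letting them permute points with coordinates in finite rings.

That method is not available for birational transformations, which are not defined at every point. Cantat \cite{Cantat} asked whether the finitely generated subgroups of the plane Cremona group $\Cr_2(k)=\Bir(\PP^2_k)$ are nevertheless residually finite (see also \cite{Cornulier2,LonjouSurvey,Urech}). These groups need not be linear \cite{Cornulier2}, but some consequences of residual finiteness have been established. Cornulier \cite{Cornulier1} proved that they are sofic, and Urech \cite{Urech} that the simple ones are finite. D\'eserti \cite{Deserti} showed that $\Cr_2(\mathbf C)$ itself is Hopfian, but this property does not pass to subgroups. To our knowledge, the Hopf problem for the finitely generated subgroups has remained open. We settle it over every field.

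\begin{theorem}\label{Hopf}
Let $X$ be a geometrically integral surface over a field. Every finitely generated subgroup of $\Bir(X)$ is Hopfian.
\end{theorem}

The essential case is $X=\PP^2$, which we treat by reducing the transformations modulo a prime. This leads to the infinite groups $\Cr_2(\F_q)$, whose geometry is described by the next theorem. The terms are defined in Sections \ref{pencils} and \ref{relhyp}.

\begin{theorem}\label{Main}
For every finite field $\F_q$, the group $\Cr_2(\F_q)$ has finitely many orbits of pencils of genus at most one, and it is hyperbolic relative to their stabilizers. These stabilizers are linear groups.
\end{theorem}

Together with a theorem of Groves and Hull \cite{GH}, this gives an analog of the Hilbert basis theorem, from which we deduce Theorem \ref{Hopf}.

\begin{corollary}\label{Noether}
Every finitely generated subgroup of $\Cr_2(\overline{\F}_p)$ is equationally Noetherian.
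\end{corollary}

We do not answer Cantat's question itself. Residual finiteness is not a formal consequence of Theorem \ref{Main}, since a hyperbolic group need not be residually finite \cite{OpenAI}.

\subsection{Earlier work}

Cantat \cite{Cantat} studied $\Cr_2(k)$ through its action on an infinite dimensional hyperbolic space. Cantat and Lamy \cite{CL}, and Lonjou \cite{Lonjou1} for arbitrary fields, used this action to construct normal subgroups. The work closest to Theorem \ref{Main} is Lonjou's \cite{Lonjou2,Lonjou3}, over algebraically closed fields. She describes the Voronoi cells of a convex subset of the hyperbolic space, finds the de Jonqui\`eres and Halphen classes on their boundaries, and constructs a hyperbolic graph from them. Our convex set is a variant of hers, and the idea of extracting a hyperbolic graph from it is also hers. We replace the Voronoi cells by a cover obtained from the minimal model program, and show that over a finite field the resulting graph is fine and has finite quotient.

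\section{Definitions and background}\label{background}

In Sections \ref{background}, \ref{nef} and \ref{graph}, the field $k$ is finite and $G=\Cr_2(k)$. A \emph{model} is a smooth projective surface $S$ over $k$ whose function field is identified with $k(x,y)$. Every model has $\chi(\mathcal O_S)=1$, $h^0(2K_S)=0$ and $K_S^2\le 9$.

\subsection{The Picard--Manin lattice}

Let $\cZ$ be the direct limit of the groups $\Pic(S)$ under pullback by birational morphisms of models, and put $\cZ_\R=\cZ\otimes\R$. We do not complete this space, so each of its elements lives on some model. Pullback preserves intersection numbers, nefness, the dimension $h^0$, and the linear form
\[ \kappa(D)=-K_S\cdot D . \]
All of these are therefore defined on $\cZ$, and the natural action of $G$ preserves them. We write $\ell$ for the class of a line. Its stabilizer is the finite group $\PGL_3(k)$.

Suppose that $D\in\cZ$ and $D\cdot\ell\ge0$. On a model $S$ which carries $D$ and dominates $\PP^2$, we have $(K_S-D)\cdot\ell<0$. Thus $h^2(D)=0$, and Riemann--Roch gives
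\begin{equation}\label{RR}
h^0(D)\ \ge\ 1+\tfrac12\big(D^2+\kappa(D)\big).
\end{equation}
If $h^0(D)\ge2$, the sections of $D$ define a morphism to projective space on a sufficiently high model. We call the pullback $H\in\cZ$ of the hyperplane class the \emph{free part} of $D$. It is nef and nonzero, and $D-H$ is effective.

\subsection{The hyperbolic space}

All nef classes lie in the cone $\cC=\{x\in\cZ_\R : x^2\ge0,\ x\cdot\ell\ge0\}$. By the Hodge index theorem, for $x,y,h\in\cC$ with $h^2>0$,
\begin{equation}\label{Hodge}
\sqrt{x^2\,y^2}\ \le\ x\cdot y\ \le\ \frac{2\,(x\cdot h)(y\cdot h)}{h^2}.
\end{equation}
The second inequality is Cauchy--Schwarz applied to the components of $x$ and $y$ in $h^\perp$. Moreover, two nonzero elements of $\cC$ are orthogonal only if they are isotropic and proportional.

Give $\HH=\{x\in\cC: x^2=1\}$ the metric $\cosh d(x,y)=x\cdot y$. Any three points lie in a totally geodesic hyperbolic plane, so $\HH$ is a geodesic space with $1$--slim triangles. We work in the convex $G$--invariant subset
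\[ \cN=\{x\in\HH : x \text{ is nef and } \kappa(x)\ge0\}, \]
which contains $\ell$.

\subsection{Pencils}\label{pencils}

A \emph{pencil} is a subfield $k(t)$ of $k(x,y)$ which is algebraically closed in $k(x,y)$. On a suitable model it is given by a morphism $S\to\PP^1$ with connected fibers. The generic fiber is a regular projective curve over $k(t)$, and it is geometrically integral \cite[Chapter 7]{Badescu}. Its arithmetic genus $g$ is the \emph{genus} of the pencil.

The class $f\in\cZ$ of the fiber over a rational point is nef, with
\[ f^2=0,\qquad \kappa(f)=2-2g. \]
An effective divisor whose class is proportional to $f$ is vertical. Hence $k(t)$ is the field generated by the ratios of sections of such classes. In particular, a pencil and the ray through its class $f$ have the same stabilizer in $G$.

\subsection{Extremal contractions}

We use the following form of the cone and contraction theorems for surfaces over a perfect field (see \cite[Section III.2]{Kollar}).

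\begin{theorem}[Mori]\label{Mori}
Let $S$ be a model and let $D\in\Pic(S)\otimes\R$ be nef. If $K_S+D$ is not nef, then one of the following holds.
\begin{itemize}
\item[(a)] $S$ is the blow-up of a closed point of another model, and the exceptional curve $e$ satisfies $(K_S+D)\cdot e<0$.
\item[(b)] There is a pencil $S\to\PP^1$ of genus zero whose class satisfies $(K_S+D)\cdot f<0$.
\item[(c)] $\Pic(S)$ has rank one, and $-K_S$ and $-(K_S+D)$ are ample.
\end{itemize}
\end{theorem}

\section{Relative hyperbolicity and equations}\label{relhyp}

This section states the results from group theory that we need.

\subsection{Fine hyperbolic graphs}

A graph is \emph{fine} if each edge lies in only finitely many embedded circuits of any given length. Suppose that a countable group acts on a connected, fine, hyperbolic graph, with finite edge stabilizers and finitely many orbits of edges. Following Bowditch \cite{Bowditch1}, the group is then \emph{hyperbolic relative to} the infinite vertex stabilizers, taken up to conjugacy. Hruska \cite{Hruska} showed that this agrees with Osin's definition \cite{Osin}, without any assumption of finite generation.

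\begin{theorem}[Masur--Schleimer, Bowditch; \cite{MS,Bowditch2}]\label{Guess}
Let $\cG$ be a connected graph and let $h\ge0$. Suppose that for all vertices $u,v$ there is a connected subgraph $L(u,v)$ containing $u$ and $v$, such that
\begin{itemize}
\item[(a)] $L(u,v)$ lies in the $h$--neighborhood of $L(u,w)\cup L(w,v)$ for all $u,v,w$, and
\item[(b)] $L(u,v)$ has diameter at most $h$ in $\cG$ whenever $d(u,v)\le1$.
\end{itemize}
Then $\cG$ is hyperbolic.
\end{theorem}

The next statement is \cite[Theorem 2.44]{Osin}, applied to a finite relative generating set that contains the given subset.

\begin{theorem}[Osin]\label{Core}
Suppose that a group is hyperbolic relative to subgroups $P_1,\dots,P_m$. Then each of its finite subsets lies in a finitely generated subgroup $Q$ which is hyperbolic relative to finitely generated subgroups $Q_i\le P_i$.
\end{theorem}

\subsection{Equationally Noetherian groups}

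A group $Q$ is \emph{equationally Noetherian} if, for each $n$, every set of words in $n$ variables has the same solutions in $Q^n$ as one of its finite subsets. Equivalently, every descending chain of solution sets in $Q^n$ stabilizes. This property passes to subgroups. Linear groups have it by the Hilbert basis theorem (see \cite{BMR}). The following theorem builds on Sela's work on hyperbolic groups \cite{Sela}.

\begin{theorem}[Groves--Hull; \cite{GH}]\label{GrovesHull}
A finitely generated group which is hyperbolic relative to equationally Noetherian subgroups is equationally Noetherian.
\end{theorem}

\section{Nef classes over a finite field}\label{nef}

In this section we show that big nef classes with $\kappa\ge0$ and bounded square fall into finitely many $G$--orbits, and we identify the isotropic nef classes with $\kappa\ge0$.

\subsection{Big classes}

\begin{lemma}\label{Proper}
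Let $h\in\cC$ with $h^2>0$. For each $R$, only finitely many nef classes $M\in\cZ$ satisfy $M\cdot h\le R$. The stabilizer of $h$ in $G$ is finite.
\end{lemma}

\begin{pf}
By \eqref{Hodge}, the degree $a=M\cdot\ell$ is bounded, so we may fix it. Represent $M$ on an iterated blow-up of $\PP^2$ at closed points $p$ of degrees $d_p$, and let $e_p$ be the total transforms of the exceptional curves. Write $M=a\ell-\sum m_pe_p$. Then $m_p\ge0$, and $M^2\ge0$ gives $\sum d_pm_p^2\le a^2$.

If $p'$ lies over $p$, then $e_p-e_{p'}$ is effective, so $d_pm_p\ge d_{p'}m_{p'}$. Thus $m_{p'}>0$ implies $m_p>0$. It follows that $M$ lives on a surface obtained from $\PP^2$ by at most $a^2$ blow-ups of closed points of degree at most $a^2$. Since $k$ is finite, there are finitely many such sequences of blow-ups. The coefficients $m_p$ are bounded, and the first assertion follows.

If $g$ fixes $h$, then $g\ell\cdot h=\ell\cdot h$. So there are finitely many possibilities for $g\ell$, and hence for $g$.
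\end{pf}

\begin{lemma}\label{Birational}
If $M\in\cZ$ is nef, with $M^2>0$ and $\kappa(M)\ge0$, then the map defined by $|12M|$ is birational onto its image.
\end{lemma}

\begin{pf}
We may extend scalars to $\overline k$. Put $s=M^2$. For $m=3,12$, let $Y_m$ be the image of the map defined by $|mM|$, let $L_m\subset\overline k(x,y)$ be its function field, and let $H_m$ be the free part of $mM$. Then $L_3\subset L_{12}$. Since $M$ and $H_m$ are nef and $mM-H_m$ is effective,
\[ M\cdot H_3\le3s,\qquad H_3^2\le9s,\qquad H_3\cdot H_{12}\le36s. \]

By \eqref{RR}, $Y_3$ spans a projective space of dimension $r\ge9s/2$. In particular $r\ge5$. If $Y_3$ were a curve, its degree would be at least $r$. Then $H_3$ would be numerically a sum of at least $r$ nonzero integral nef classes. Each of these meets $M$ positively, so $r\le M\cdot H_3\le3s$, which is false. Thus $Y_3$ is a surface, of degree at least $r-1$. The degree $d$ of $\overline k(x,y)$ over $L_3$ satisfies
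\[ d(r-1)\le H_3^2\le9s\le2r, \]
and so $d\le2$.

Suppose that $L_{12}\ne\overline k(x,y)$. Then $L_3=L_{12}$ and $d=2$. Choose a smooth projective surface $T$ with this function field which dominates both $Y_3$ and $Y_{12}$. Let $A$ and $B$ be the respective pullbacks to $T$ of the hyperplane classes. They pull back in turn to $H_3$ and $H_{12}$, so
\[ a:=A^2\ge r-1\ge\tfrac72s,\qquad b:=A\cdot B=\tfrac12H_3\cdot H_{12}\le18s. \]

Since $T\to Y_3$ is birational, Bertini's theorem gives an integral curve $C$ in the class $A$. A line bundle of degree $e\ge0$ on $C$ has at most $e+1$ independent sections. Also $B-iA$ is not effective for $i>b/a$, because $A$ is nef. Restricting $B,B-A,B-2A,\dots$ to $C$, we obtain
\begin{align*}
h^0(T,B)&\le\sum_{0\le i\le b/a}(b-ia+1)\ \le\ 1+b+\frac{b^2}{2a}+\frac ba\\
&\le 1+18s+\tfrac{324}{7}s+\tfrac{36}{7}\ <\ 1+70s .
\end{align*}
But $h^0(T,B)\ge h^0(12M)\ge1+72s$ by \eqref{RR}, a contradiction.
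\end{pf}

\begin{proposition}\label{Orbits}
For each $B$, the nef classes $M\in\cZ$ with $0<M^2\le B$ and $\kappa(M)\ge0$ form finitely many $G$--orbits.
\end{proposition}

\begin{pf}
For each such $M$, choose a basis of the sections of $12M$. By Lemma \ref{Birational}, this gives a birational map $\varphi_M$ from $\PP^2$ to a geometrically integral surface $Y_M\subset\PP^r_k$ of degree $\delta\le144B$, with $r\le\delta+1$. Such a surface is cut out, as a set, by the forms of degree $\delta$ that vanish on it. Since $k$ is finite, only finitely many surfaces $Y_M$ occur.

Now fix $M_0$ and suppose that $Y_M=Y_{M_0}$. Let $H$ and $H_0$ be the free parts of $12M$ and $12M_0$. The element $g=\varphi_{M_0}^{-1}\circ\varphi_M$ of $G$ carries $H$ to $H_0$, so
\[ gM\cdot H_0=M\cdot H\le12B. \]
As $H_0^2>0$, Lemma \ref{Proper} leaves finitely many possibilities for $gM$.
\end{pf}

\subsection{Isotropic classes}

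The case $\kappa=0$ of the next lemma is a known argument over finite fields; compare Totaro \cite{Totaro}.

\begin{lemma}\label{Isotropic}
Let $v\in\cZ$ be a nonzero nef class with $v^2=0$ and $\kappa(v)\ge0$. Then $v$ is proportional to the class of a pencil of genus at most one.
\end{lemma}

\begin{pf}
We first show that $h^0(mv)\ge2$ for some $m\ge1$. If $\kappa(v)>0$, this follows from \eqref{RR}. Suppose that $\kappa(v)=0$ and that there is no such $m$. Work on a model which carries $v$ and dominates $\PP^2$. For all $m\ge0$ we have $\chi(mv)=1$ and $h^2(mv)=0$, and therefore $h^0(mv)=1$ and $h^1(mv)=0$. Let $D$ be the effective divisor of class $v$. The sequence
\[ 0\to\mathcal O((m-1)D)\to\mathcal O(mD)\to\mathcal O_D(mD)\to0 \]
shows that $\mathcal O_D(mD)$ has no nonzero section for $m\ge1$. However, $D$ is nef and $D^2=0$, so $\mathcal O_D(D)$ has degree zero on every component of $D$. A numerically trivial line bundle on a projective scheme over a finite field has finite order \cite{Keel}. Hence some $\mathcal O_D(mD)$ is trivial, a contradiction.

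Now let $H$ be the free part of $mv$. Then $0\le H\cdot v\le mv^2=0$, so $H$ is proportional to $v$ and $H^2=0$. The morphism defined by $H$ therefore maps onto a curve. The base of its Stein factorization has genus zero, and so is $\PP^1$ because $k$ is finite. This gives a pencil whose class $f$ is a positive multiple of $v$, and $2-2g=\kappa(f)\ge0$.
\end{pf}

\begin{lemma}\label{Linear}
The stabilizer in $G$ of a pencil of genus at most one is linear.
\end{lemma}

\begin{pf}
The stabilizer acts on $k(t)$ through the finite group $\PGL_2(k)$. The kernel is the automorphism group of the generic fiber $C$ over $k(t)$. A finite extension of a linear group is linear, so it suffices to treat this kernel.

If $C$ is smooth of genus one, the translations have finite index in $\Aut(C)$. They form a finitely generated abelian group by the Mordell--Weil theorem for the global field $k(t)$. Otherwise the normalization of $C$ over $\overline{k(t)}$ is $\PP^1$, and $\Aut(C)$ embeds in $\PGL_2(\overline{k(t)})$.
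\end{pf}

\section{Relative hyperbolicity of $\Cr_2(\F_q)$}\label{graph}

We now prove Theorem \ref{Main}. The graph will come from a cover of $\cN$ by balls and horoballs, which the next proposition provides.

\subsection{A cover of $\cN$}

\begin{proposition}\label{Cover}
For every $c\in\cN$ there is a nonzero nef class $M\in\cZ$ with $\kappa(M)\ge0$ and $c\cdot M\le38$.
\end{proposition}

\begin{pf}
Let $S$ be a model carrying $c$. Apply Theorem \ref{Mori} with $D=c/2$. In case (a), contract $e$, replace $c$ by its pushforward, which is again nef, and repeat. The process ends with a morphism of models $\pi:S\to S'$. Put
\[ c'=\pi_*c,\qquad K=K_{S'},\qquad P=K+\tfrac12c'. \]
Either $P$ is nef, or one of (b) and (c) holds on $S'$. Note that $c\cdot M=c'\cdot M$ for all $M\in\Pic(S')$.

In case (b), take $M=f$. Then $\kappa(M)=2$ and $c\cdot M<4$. In case (c), take $M=-K$. Then $\kappa(M)=K^2>0$ and $c\cdot M<2K^2\le18$.

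Assume from now on that $P$ is nef. Each contracted curve was negative against the adjoint class, so $K_S+\frac12c-\pi^*P$ is effective. Intersecting with the nef class $c$ gives
\[ 0\ \le\ P\cdot c'\ \le\ (K_S+\tfrac12c)\cdot c\ =\ \tfrac12-\kappa(c)\ \le\ \tfrac12 . \]
We also have $P^2\ge0$, $c'^2\ge c^2=1$, and
\[ K^2=P^2-P\cdot c'+\tfrac14c'^2. \]
Thus $K^2\ge-\frac14$, and since $K^2$ is an integer, $K^2\ge0$. The same identity and $K^2\le9$ give $c'^2\le38$. Consequently
\begin{equation}\label{nineteen}
-K\cdot c'=\tfrac12c'^2-P\cdot c'\le19 .
\end{equation}
By Riemann--Roch, $h^0(-K)\ge1+K^2\ge1$. If $-K$ is nef, we take $M=-K$ and are done.

Suppose that $-K$ is not nef. We claim that $h^0(-2K)\ge2$. This is clear if $K^2>0$, so let $K^2=0$. Choose an integral curve $C\subset S'$ with $K\cdot C>0$, and let $d$ be the degree over $k$ of the field $H^0(C,\mathcal O_C)$. Then $d$ divides $K\cdot C$, and adjunction gives $K\cdot C+C^2\ge-2d$. The curve $C$ is a component of every anticanonical divisor, so $E=-2K-C$ is effective. Moreover
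\[ E^2+\kappa(E)=5K\cdot C+C^2\ge4d-2d\ge2. \]
By \eqref{RR}, $h^0(-2K)\ge h^0(E)\ge2$, as claimed.

Let $M\in\Pic(S')$ be obtained from $-2K$ by subtracting the fixed curves of $|-2K|$, with their multiplicities. Then $M$ is nonzero and nef. Since $-K$ is effective, $\kappa(M)=-K\cdot M\ge0$. Finally, $c\cdot M\le-2K\cdot c'\le38$ by \eqref{nineteen}.
\end{pf}

\subsection{The graph}

For a primitive nef class $v\in\cZ$ with $\kappa(v)\ge0$, put
\[ U_v=\{x\in\cN: x\cdot v\le38\}. \]
This is the intersection of $\cN$ with a ball or a horoball, so it is convex. The vertices of the graph $\cG$ are the classes $v$ for which $U_v$ is nonempty. Two distinct vertices $u,v$ are adjacent if there are points $x\in U_u$ and $y\in U_v$ with $d(x,y)\le1$. The group $G$ acts on $\cG$, and the sets $U_v$ cover $\cN$ by Proposition \ref{Cover}.

If $v$ is isotropic, then $U_v$ contains the normalization of $\ell+tv$ for large $t$. By Lemma \ref{Isotropic} and Section \ref{pencils}, the isotropic vertices therefore correspond bijectively and equivariantly to the pencils of genus at most one.

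Put $R=8\cdot38^2$. We record that
\begin{equation}\label{bounds}
v^2\le R,\qquad u\cdot v\ge1\ \text{ if } u\ne v,\qquad u\cdot v\le R\ \text{ if $u,v$ are adjacent.}
\end{equation}
The first bound follows from \eqref{Hodge}. The second holds because distinct primitive nef classes are not proportional. For the third, take $x,y$ as in the definition of adjacency, so that $x\cdot y\le\cosh1<2$. Two applications of \eqref{Hodge} give $v\cdot x\le2(v\cdot y)(x\cdot y)\le4\cdot38$, and then $u\cdot v\le2(u\cdot x)(v\cdot x)\le R$.

\begin{lemma}\label{Hyperbolic}
The graph $\cG$ is connected and hyperbolic.
\end{lemma}

\begin{pf}
Let $x\in U_u$ and $y\in U_v$ with $d(x,y)\le n$, where $n$ is a positive integer. Divide the segment $[x,y]\subset\cN$ into $n$ equal parts, and for each interior division point choose a set $U_w$ containing it. This shows:
\begin{itemize}
\item[$(*)$] $u$ and $v$ are joined by a path of length at most $n$, each of whose vertices $w$ has $U_w\cap[x,y]\ne\emptyset$.
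\end{itemize}
In particular, $\cG$ is connected.

Choose a point $x_v\in U_v$ for each vertex $v$. Let $L(u,v)$ be the full subgraph on the vertices $w$ for which $U_w$ meets $[x_u,x_v]$. It contains $u$ and $v$, and it is connected by $(*)$. Since triangles in $\cN$ are $1$--slim, each vertex of $L(u,v)$ is within distance one of $L(u,w)\cup L(w,v)$.

Suppose that $u$ and $v$ are equal or adjacent, and choose $y_u\in U_u$ and $y_v\in U_v$ with $d(y_u,y_v)\le1$. The segment $[x_u,x_v]$ lies in the $2$--neighborhood of
\[ [x_u,y_u]\cup[y_u,y_v]\cup[y_v,x_v]. \]
By convexity, it lies in the $3$--neighborhood of $U_u\cup U_v$. By $(*)$, every vertex of $L(u,v)$ is then within distance three of $u$ or $v$. Thus Theorem \ref{Guess} applies with $h=8$.
\end{pf}

\begin{lemma}\label{Fine}
The graph $\cG$ is fine.
\end{lemma}

\begin{pf}
Fix adjacent vertices $u,w$ and an integer $n$. We show that only finitely many neighbors $v$ of $w$ are joined to $u$ by a path of length at most $n$ that avoids $w$. This suffices, for then two consecutive vertices of an embedded circuit of length $n$ leave finitely many choices for the next one.

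If $w^2>0$, then $w$ has finitely many neighbors by \eqref{bounds} and Lemma \ref{Proper}. Suppose that $w^2=0$. The intersection form is negative semidefinite on $w^\perp$, so $\|z\|=\sqrt{-z^2}$ is a seminorm there. For a vertex $a\ne w$, put $\bar a=a/(a\cdot w)$. Then $\bar a-\bar b\in w^\perp$, and
\[ \|\bar a-\bar b\|^2=2\,\bar a\cdot\bar b-\bar a^2-\bar b^2. \]
By \eqref{bounds}, this is at most $2R$ when $a$ and $b$ are adjacent. The triangle inequality along the path gives $\|\bar u-\bar v\|^2\le2Rn^2$. Since $\bar u^2,\bar v^2\le R$, it follows that $\bar u\cdot\bar v\le R(n^2+1)$. Using $u\cdot w\le R$ and $v\cdot w\le R$, we conclude that
\[ v\cdot(u+w)\le R^3(n^2+1)+R. \]
As $(u+w)^2>0$, Lemma \ref{Proper} leaves finitely many possibilities for $v$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{Main}]
To an edge $\{u,v\}$ associate the nef class $h=u+v$. It has $\kappa(h)\ge0$, and $0<h^2\le4R$ by \eqref{bounds}. By Proposition \ref{Orbits}, these classes $h$ lie in finitely many orbits. Each of them comes from finitely many edges, by Lemma \ref{Proper} and the bound $u\cdot h\le2R$. Hence there are finitely many orbits of edges. The stabilizer of an edge fixes $h$, and so is finite by Lemma \ref{Proper}.

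With Lemmas \ref{Hyperbolic} and \ref{Fine}, this shows that $G$ is hyperbolic relative to the infinite vertex stabilizers. Since $\cG$ is connected, there are also finitely many orbits of vertices. A vertex of positive square has finite stabilizer by Lemma \ref{Proper}. The remaining vertices are the pencils of genus at most one, and their stabilizers are linear by Lemma \ref{Linear}.
\end{pf}

\begin{remark}
Theorem \ref{Main} fails over every infinite field $k$. The stabilizers of the pencils $k(x)$ and $k(y)$ both contain $\PGL_2(k)\times\PGL_2(k)$, whereas distinct maximal parabolic subgroups of a relatively hyperbolic group have finite intersection.
\end{remark}

\section{The Hopf property}

\begin{pf}[Proof of Corollary \ref{Noether}]
A finitely generated subgroup of $\Cr_2(\overline\F_p)$ lies in some $\Cr_2(\F_q)$. By Theorems \ref{Main} and \ref{Core}, it lies in a finitely generated group which is hyperbolic relative to linear subgroups. That group is equationally Noetherian by Theorem \ref{GrovesHull}, and so are its subgroups.
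\end{pf}

From now on, $k$ is an arbitrary field. The passage to finite fields is standard (compare \cite{BL,Cornulier1,Urech}), and we include the argument.

\begin{lemma}\label{Reduce}
Let $\Gamma\le\Cr_2(k)$ be finitely generated and let $1\ne\gamma\in\Gamma$. There are a finite field $\F_q$ and a homomorphism $\rho:\Gamma\to\Cr_2(\F_q)$ with $\rho(\gamma)\ne1$.
\end{lemma}

\begin{pf}
Choose a finite symmetric generating set. Represent each generator $s$ by a triple $P_s$ of forms of equal degree in $z=(z_0,z_1,z_2)$. For a word $w$, let $P_w$ be the triple obtained by substitution, without canceling common factors. Then $w$ represents the identity exactly when the $2\times2$ minors of the pair $(P_w,z)$ vanish. In particular, $P_{s^{-1}}(P_s(z))=h_s(z)\,z$ for a nonzero form $h_s$.

Let $A\subset k$ be the ring generated by the coefficients of the $P_s$. Enlarge $A$ by inverting a nonzero coefficient of each $h_s$, and a nonzero coefficient of one of the minors for a word representing $\gamma$. The ring $A$ is finitely generated, so its quotient by a maximal ideal is a finite field $\F_q$.

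Each $h_s$ has nonzero reduction, so the reduction of $P_s$ defines a birational map, whose inverse is defined by the reduction of $P_{s^{-1}}$. As these maps are dominant, the reduction of each $P_w$ is nonzero and represents the corresponding composite. Minors that vanish in $A$ also vanish in $\F_q$, so reduction defines a homomorphism $\rho$. By the choice of $A$, we have $\rho(\gamma)\ne1$.
\end{pf}

The final step is the usual argument that derives the Hopf property from the descending chain condition (compare \cite{BMR}).

\medskip
\begin{pf}[Proof of Theorem \ref{Hopf}]
We may assume that $k$ is algebraically closed. If $X$ is not rational, the finitely generated subgroups of $\Bir(X)$ are residually finite by Section \ref{appendix}, and hence Hopfian \cite{Malcev}.

So let $\Gamma\le\Cr_2(k)$ be finitely generated, and let $\phi:\Gamma\to\Gamma$ be a surjective homomorphism. Suppose that $1\ne\gamma\in\ker\phi$. Choose $\rho$ as in Lemma \ref{Reduce} and put $Q=\rho(\Gamma)$. This group is equationally Noetherian by Corollary \ref{Noether}. Since $\phi^n$ is surjective,
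\[ V_n:=\{\theta\in\Hom(\Gamma,Q):\theta(\ker\phi^n)=1\}=\{\theta\circ\phi^n:\theta\in\Hom(\Gamma,Q)\}. \]
A choice of $r$ generators of $\Gamma$ identifies the $V_n$ with a descending chain of solution sets in $Q^r$. Hence $V_n=V_{n+1}$ for some $n$. In particular, $\rho\circ\phi^n=\theta\circ\phi^{n+1}$ for some $\theta$. Canceling the surjection $\phi^n$ gives $\rho=\theta\circ\phi$. Then $\rho(\gamma)=1$, a contradiction.
\end{pf}

\section{Appendix: non-rational surfaces}\label{appendix}

Let $X$ be a non-rational surface over an algebraically closed field $k$, and let $\Gamma\le\Bir(X)$ be finitely generated. We check that $\Gamma$ is residually finite; only classical arguments are needed.

If $X$ is not ruled, then $\Bir(X)$ is the automorphism group of its minimal model \cite{Badescu}. Finitely generated groups of automorphisms of a variety are residually finite \cite{BL}.

Otherwise $X$ is birational to $C\times\PP^1$ for a smooth projective curve $C$ of positive genus, and
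\[ \Bir(X)=\PGL_2(k(C))\rtimes\Aut(C). \]
Fix $1\ne\gamma\in\Gamma$ and a finite generating set containing $\gamma$. Write each generator as a matrix together with an automorphism of $C$. Spread $C$ and these automorphisms out to a smooth projective curve $C_A$ with geometrically integral fibers over a finitely generated ring $A\subset k$, in such a way that the matrix entries are rational functions on $C_A$. After inverting an element of $A$, we may assume that at the generic point of every fiber the entries are regular and the determinants are units, and that $\gamma$ is nontrivial on every fiber.

Let $C_0$ be a closed fiber, defined over $\F_q$. The local ring of $C_A$ at the generic point of $C_0$ is invariant under $\Aut_A(C_A)$. Reduction therefore gives a homomorphism
\[ \Gamma\longrightarrow\PGL_2(\F_q(C_0))\rtimes\Aut_{\F_q}(C_0) \]
which does not kill $\gamma$. The group $\Aut_{\F_q}(C_0)$ is finite, so the target is linear. By Malcev's theorem, $\gamma$ survives in a finite quotient of $\Gamma$.

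\end{document}
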